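\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumptionA}{Assumption A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}

\title{A Unique Invariant Ground State for the\\ Random-Plaquette Gauge Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

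\begin{abstract}
We consider the three-dimensional \(\Z_2\) gauge theory with independent
random plaquette couplings and, more generally, the minimum-weight even
subgraph of \(\Z^d\), \(d\ge3\). The couplings have a positive density and
finite variance. They may be symmetric, or biased with a symmetric part that
percolates. We prove that there is exactly one translation-invariant ground
state and that it is a function of the couplings. Every nearly optimal
configuration agrees with it on almost all edges. In particular, the model has
no incongruent ground states. We deduce a central limit theorem for the ground
state energy. The proof rests on a constrained two-replica problem, a
reflection symmetry of its domain walls, and a growth theorem for stationary
sums with such a symmetry.
\end{abstract}

\section{Introduction and main result}

A short-range disordered system raises two separate questions at zero
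temperature. The first concerns the optimal energy, which has a deterministic
density and a variance of the order of the volume under general hypotheses
\cite{WA}. The second concerns the optimizer: can two configurations differ on
a positive fraction of the system while both have the optimal energy density?
For spin glasses this is the problem of incongruent ground states, which
divides the droplet picture \cite{FH} from the many-state pictures
modeled on mean-field theory \cite{MPV}; see \cite{NS01}. In random
combinatorial optimization, a negative answer is called asymptotic essential
uniqueness \cite{Aldous,AS}.

We answer the second question for a strongly frustrated model in three
dimensions. The random-plaquette gauge model has spins \(\sigma_l=\pm1\) on the
links of the cubic lattice and the formal Hamiltonian
\[
 -\sum_{P}J_P\prod_{l\in\partial P}\sigma_l ,
\]
where \(P\) ranges over plaquettes and the couplings \(J_P\) are i.i.d. It is
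the disordered version of Wegner's gauge theory \cite{Wegner}. It also
describes the toric code with noisy measurements, and its ground state is the
output of the minimum-weight decoder \cite{DKLP,WHP}.

Plaquettes are edges of the dual lattice, and the six plaquette variables
around a cube have product one. Up to gauge equivalence, the model is
therefore the case \(d=3\) of the following one. Let \(\cE\) be the edge set of
\(\Z^d\), and set
\begin{equation}\label{eq:model}
 \Omega=\Big\{b\in\{-1,1\}^{\cE}:\ \prod_{e\ni v}b_e=1
 \text{ for all }v\in\Z^d\Big\},
 \qquad H(b)=-\sum_{e\in\cE}J_eb_e .
\end{equation}
The edges with \(b_e=-1\) form a subgraph with even degrees, and \(H\) is, up
to a constant, twice its total coupling. For \(d=2\), \eqref{eq:model} is the
Edwards--Anderson spin glass.

When negative couplings are rare, a Peierls argument applies. We are concerned
with the opposite regime, which has no small parameter. It is described by the
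gauge-invariant variables
\[
 \omega=(w,\phi),\qquad w_e=|J_e|,\qquad \phi_v=\prod_{e\ni v}\sgn J_e .
\]
Let \(\theta_u\) be the involution that changes the sign of \(\phi_u\) and
leaves the rest of \(\omega\) unchanged.

\begin{assumptionA}
Let \(d\ge3\).
\begin{enumerate}
\item The couplings \((J_e)_{e\in\cE}\) are i.i.d., with finite variance and a
strictly positive density \(\varphi\) on \(\R\).
\item The laws of \(\omega\) and \(\theta_0\omega\) are equivalent.
\end{enumerate}
\end{assumptionA}

\begin{remark}
By Lemma~\ref{lem:criterion}, the second condition holds whenever
\begin{equation}\label{eq:criterion}
 \int_\R\min\{\varphi(x),\varphi(-x)\}\dd x>p_c(\Z^d),
\end{equation}
where \(p_c(\Z^d)\le1/2\) is the bond percolation threshold. This covers every
symmetric density. For Gaussian couplings with mean \(\mu\ge0\) and unit
variance, \eqref{eq:criterion} reads \(\PP(J_e<0)>p_c(\Z^d)/2\). As
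\(d\to\infty\), it allows \(\mu\le(1-\varepsilon)\sqrt{2\log d}\). For
comparison, when \(\mu>\sqrt{2\log(2d-1)}\), a union bound shows that only
finitely many cycles through the origin have negative total coupling.
\end{remark}

\paragraph{Derivation of the wall reflection.}
We first describe informally the symmetry behind the result. Suppose that two
ground states \(b,b'\) differ along a doubly infinite path
\((e_k)_{k\in\Z}\), and set \(X_k=J_{e_k}b_{e_k}\). The partial sums of \(X\)
measure the energy difference between the two states along this wall. Their
total energy does not involve the couplings on the wall.

Reverse the signs of the couplings \(J_{e_k}\), \(k\ge1\). The total energy of
the pair is unchanged, and \(X\) becomes
\begin{equation}\label{eq:reflection}
 \sR X=(\ldots,X_{-1},X_0,-X_1,-X_2,\ldots).
\end{equation}
Infinitely many couplings have changed, but \(\omega\) has changed only at the
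vertex between \(e_0\) and \(e_1\). One may thus expect that the laws of \(X\)
and \(\sR X\) are not mutually singular. Distant parts of the wall then carry
almost independent signs, and sums over \(\ell\) edges should reach
\(\ell^{1/2-o(1)}\). However, the wall can be cut into pieces of length
\(\ell\) at a cost of order \(\ell^{1/d}\) per piece, and the better state can
be chosen on each piece. For \(d\ge3\) this would lower the energy density.

To state the theorem, let \(\Lambda_L=\{-L,\ldots,L\}^d\) and
\(n=|\Lambda_L|\). Let \(\cE_L\) be the set of edges with an endpoint in
\(\Lambda_L\), and let \(\Omega_L\) be the set of \(b\in\{-1,1\}^{\cE_L}\) that
satisfy the constraint in \eqref{eq:model} at every \(v\in\Lambda_L\). Write
\[
 \langle J,b\rangle=\sum_{e\in\cE_L}J_eb_e,\qquad
 F_L=\max_{b\in\Omega_L}\langle J,b\rangle,\qquad
 d_L(b,b')=\#\{e\in\cE_L:b_e\ne b'_e\}.
\]
Thus \(-F_L\) is the ground state energy with free boundary conditions.

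\begin{definition}[Ground states and invariant ground states]
A configuration \(b\in\Omega\) is a ground state for \(J\) if
\(\sum_{e\in C}J_eb_e\ge0\) for every finite cycle \(C\). We denote the set of
ground states by \(\mathcal G(J)\). An invariant ground state is a
translation-invariant law of a pair \((J,b)\) in which \(J\) has the prescribed
law and \(b\in\mathcal G(J)\) almost surely.
\end{definition}

\begin{theorem}\label{thm:main}
Under Assumption~A, there is a measurable translation-covariant map
\(J\mapsto b^*(J)\) with the following properties.
\begin{enumerate}
\item[\textup{(i)}] The law of \((J,b^*(J))\) is the unique invariant ground
state.
\item[\textup{(ii)}] Nearly optimal configurations are close to \(b^*\):
\[
 \lim_{\varepsilon\downarrow0}\limsup_{L\to\infty}\frac1n\,
 \E\max\big\{d_L(b,b^*):\ b\in\Omega_L,\
 \langle J,b\rangle\ge F_L-\varepsilon n\big\}=0 .
\]
\item[\textup{(iii)}] Almost surely,
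\(n^{-1}\sup_{b\in\mathcal G(J)}d_L(b,b^*)\to0\) as \(L\to\infty\).
\item[\textup{(iv)}] For some \(\sigma^2\in(0,\infty)\), we have
\(\operatorname{Var}(F_L)/n\to\sigma^2\) and
\(n^{-1/2}(F_L-\E F_L)\Rightarrow\mathcal N(0,\sigma^2)\).
\end{enumerate}
\end{theorem}

Part (iii) covers all ground states at once, including those produced by
boundary conditions that depend on the couplings. It does not exclude ground
states that differ from \(b^*\) on a set of density zero. The theorem makes no
claim about biased laws that violate Assumption~A, or about the
Edwards--Anderson model in three dimensions, whose walls are surfaces.

\paragraph{Comparison with the planar domain-wall theory.}
The closest earlier work concerns \(d=2\). Newman and Stein \cite{NS01} proved
that two ground states sampled from translation-covariant metastates differ by
at most one domain wall. They excluded several walls by studying the paths
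that join neighboring walls. Uniqueness in the half-plane was obtained by
Arguin--Damron--Newman--Stein \cite{ADNS}; see also \cite{AD}. A second
approach compares lower and upper bounds on the fluctuations of the energy
difference between two states \cite{AW,ANSW}. It is applied to the planar
periodic metastate in the recent preprint \cite{NS26}.

Neither approach gives uniqueness for \(d\ge3\). Paths no longer separate
space, so walls have no natural neighbors. Also, the boundary energy of a box
has order \(L^{d-1}\) and dominates bulk fluctuations of order \(L^{d/2}\). We
compare fluctuations with cutting costs along the wall itself, where higher
dimension helps. The difficulty is that the wall is selected by the couplings,
so its energies could cancel to a high degree. The reflection
\eqref{eq:reflection} excludes such cancellation, whatever the number of walls.

\paragraph{Related literature.}
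The phase diagram of the random-plaquette model was studied in
\cite{DKLP,WHP}. Its ground state problem is a minimum-weight \(T\)-join
problem, which reduces to matching \cite{EJ}. For symmetric couplings the
terminal set \(T=\{\phi=-1\}\) is a fair Bernoulli set independent of \(w\), so
Theorem~\ref{thm:main}(ii) is asymptotic essential uniqueness for the random
\(T\)-join on \(\Z^d\). Aldous \cite{Aldous} proved this property for the
mean-field assignment problem. A related loop model is negative-weight
percolation \cite{MH}. Chatterjee \cite{Chatterjee} proved a central limit
theorem for the random-field Ising model in every dimension; that model has a
monotonicity which is absent here.

Several tools below are classical. The description of walls as unions of
infinite paths follows \cite{NS01} and the counting argument of Burton and
Keane \cite{BK}. Strengthening couplings in order to freeze edges is also a
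device of \cite{NS01}. Lemma~\ref{lem:dispersion} is a form of the dichotomy
between coboundaries and non-tight cocycles \cite{Schmidt}, and the martingale
used for (iv) is that of \cite{AW}. The percolation condition
\eqref{eq:criterion} parallels the loss threshold for topological codes
\cite{SBD}.

\paragraph{Proof strategy.}
Assume that an invariant wall exists. In a box, we maximize the average energy
gain of two configurations, subject to their wall being well spread. The
assumption implies that this constraint costs \(o(n)\). Reading the couplings
along the optimal wall and letting \(L\to\infty\) gives a stationary sequence
whose sums are not tight but grow at most like \(\ell^{1/d}\). We then show
that, at a positive fraction of vertices, a change of \(\phi\) leaves the
optimizer exactly unchanged. This gives the reflection symmetry, which forces
growth faster than any power below \(1/2\). The contradiction proves
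uniqueness, and the remaining assertions follow by compactness and a
martingale central limit theorem.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} verifies the criterion \eqref{eq:criterion} and
collects basic facts about ground states. Section~\ref{sec:wall} constructs the
stationary wall sequence. Section~\ref{sec:defect} proves its reflection
symmetry. Section~\ref{sec:growth} contains the growth theorem and can be read
independently. Section~\ref{sec:uniqueness} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

In this section, we fix notation, discuss the effect of a single change of
\(\phi\), and compare finite- and infinite-volume ground states.

\subsection{Notation}

Distances in \(\Z^d\) are graph distances. Constants \(c,C\) do not depend on
\(L\). An endpoint of an edge of \(\cE_L\) that lies outside \(\Lambda_L\)
belongs to only one edge of \(\cE_L\), and there are \(O(L^{d-1})\) such
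endpoints. Since the couplings have a density, almost surely
\begin{equation}\label{eq:generic}
 \text{no nontrivial finite integer combination of the couplings vanishes.}
\end{equation}
On \(\R^\Z\), let \((\sT X)_k=X_{k+1}\), and define \(S_0=0\) and
\(S_k-S_{k-1}=X_k\) for \(k\in\Z\). Let \(\sR_s\) reverse the signs of the
\(X_k\) with \(k>s\), so that \(\sR=\sR_0\). For a finite measure \(Q\), we
write \(Q[\Phi]=\int\Phi\dd Q\).

\subsection{Single changes of the frustration}

\begin{lemma}\label{lem:criterion}
The first part of Assumption~A and \eqref{eq:criterion} imply the second part.
\end{lemma}

\begin{proof}
Let \(\varphi_s(x)=\min\{\varphi(x),\varphi(-x)\}\) and \(p=\int\varphi_s\).
Declare the edges open independently with probability \(p\). Sample \(J_e\)
from \(\varphi_s/p\) on open edges, and from the normalized remainder on the
others. If \(v\) is in an infinite open cluster, choose an infinite
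self-avoiding open path from \(v\) as a function of the open set. Reversing the
couplings on this path preserves their conditional law and replaces \(\omega\)
by \(\theta_v\omega\). Hence, for every measurable \(A\),
\begin{equation}\label{eq:open}
 \PP(\theta_v\omega\in A,\ v\leftrightarrow\infty)
 =\PP(\omega\in A,\ v\leftrightarrow\infty).
\end{equation}
The map \(\theta_v\theta_0\) is induced by reversing the couplings on a finite
path, so it preserves null sets because \(\varphi>0\). If \(A\) is null, we
may therefore apply \eqref{eq:open} to the null set \(\theta_v\theta_0A\) and
obtain \(\PP(\theta_0\omega\in A,\ v\leftrightarrow\infty)=0\). Since
\(p>p_c\), a union over \(v\) gives \(\PP(\theta_0\omega\in A)=0\). As
\(\theta_0\) is an involution, the two laws are equivalent.
\end{proof}

Let \(r_u\) be the density of the law of \(\theta_u\omega\) with respect to the
law of \(\omega\). It is almost surely positive, and its distribution does not
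depend on \(u\). For every \(M\) and every measurable \(A\),
\begin{equation}\label{eq:modulus}
 \PP(\theta_u\omega\in A)\le M\,\PP(\omega\in A)+\E[r_0;\,r_0>M].
\end{equation}
The measure with density \(\min\{1,r_u\}\) is the minimum of the two laws, so
it is invariant under \(\theta_u\).

\subsection{Finite-volume comparison and domain walls}

Let \(B_L=2\sum|J_e|\), where the sum is over the edges with both endpoints in
the shell \(\Lambda_{L+1}\setminus\Lambda_L\). Then \(\E B_L=O(L^{d-1})\).

\begin{lemma}\label{lem:comparison}
\begin{enumerate}
\item[\textup{(i)}] Every \(b\in\mathcal G(J)\) satisfies
\(\langle J,b\rangle\ge F_L-B_L\).
\item[\textup{(ii)}] Let \(b^L\in\Omega_L\) be random, with
\(\E[F_L-\langle J,b^L\rangle]=o(n)\) along a sequence \(L\to\infty\). Extend
\(b^L\) by \(1\), and view \((J,b^L)\) from an independent uniform vertex of
\(\Lambda_L\). The resulting laws are tight, and each limit point is an
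invariant ground state.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let \(c\) attain \(F_L\). The edges of \(\cE_L\) on which \(b\) and
\(c\) differ form a graph whose odd-degree vertices lie in the shell. These
vertices are even in number and the shell is connected, so shell edges complete
the graph to a finite even subgraph. This is an edge-disjoint union of cycles.
Summing the ground state inequality over them gives the claim.

For (ii), tightness, invariance and the parity constraints are immediate. Fix a
cycle \(C\) and an integer \(M\) larger than its diameter. The translates
\(C+v\subset\Lambda_L\) with \(v\) in one residue class modulo \(M\) are
disjoint, and \(b^L\) may be reversed on any collection of them. Hence
\[
 2\sum_{v:\,C+v\subset\Lambda_L}\Big(\sum_{e\in C+v}J_eb^L_e\Big)^{-}
 \le M^d\big(F_L-\langle J,b^L\rangle\big).
\]
Take expectations and divide by \(n\). In every limit,
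\(\sum_{e\in C}J_eb_e\ge0\) almost surely.
\end{proof}

\begin{lemma}\label{lem:paths}
Let \((J,b,b')\) be translation invariant, where \(J\) has the prescribed law
and \(b,b'\in\mathcal G(J)\). Almost surely, the wall \(\{e:b_e\ne b'_e\}\) is
a vertex-disjoint union of doubly infinite paths.
\end{lemma}

\begin{proof}
All degrees in the wall are even. A cycle \(C\) in the wall would satisfy
\(\sum_CJ_eb_e=0\), contrary to \eqref{eq:generic}. The restriction of the wall
to \(\cE_L\) is thus a forest with \(O(L^{d-1})\) leaves, so it has
\(O(L^{d-1})\) vertices of degree greater than two. By invariance, there are
almost surely no such vertices.
\end{proof}

\section{Construction of the stationary wall sequence}\label{sec:wall}

In this section, we introduce the constrained problem, extract a stationary
sequence from its optimizer, and prove two bounds on the sums of that sequence.

Here and in Section~\ref{sec:defect}, we assume for contradiction that there is
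a triple as in Lemma~\ref{lem:paths} with \(\PP(b\ne b')>0\). Passing to an
ergodic component does not change the law of \(J\). We may thus assume that the
triple is ergodic and that its wall is almost surely nonempty. Choose a
nondecreasing unbounded function \(h\ge0\) such that
\begin{equation}\label{eq:h}
 \E\,h(\text{distance from \(0\) to the vertices of the wall})\le\tfrac12 .
\end{equation}

For \(y\in\{-1,0,1\}^{\cE_L}\), call \(W(y)=\{e:y_e=0\}\) the wall of \(y\).
Let \(V(y)\) be the set of its endpoints in \(\Lambda_L\), and let
\(\rho_y(v)\) be the distance from \(v\) to \(V(y)\cup\Lambda_L^c\). Define
\(\cY\) as the set of all \(y\) such that
\begin{enumerate}
\item[(a)] \(W(y)\) has no cycle, and has degree \(0\) or \(2\) at each vertex
of \(\Lambda_L\);
\item[(b)] \(\sum_{v\in\Lambda_L}h(\rho_y(v))\le n\);
\item[(c)] \(\prod_{e\ni v}y_e=1\) for every \(v\in\Lambda_L\setminus V(y)\).
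\end{enumerate}
The set \(\cY\) is deterministic. By (a), \(W(y)\) consists of \(O(L^{d-1})\)
disjoint paths with both ends outside \(\Lambda_L\). A \emph{completion} of
\(y\) is a \(c\in\Omega_L\) that equals \(y\) off the wall. On each path the
parity constraints have exactly two solutions, which are opposite. If \(c\) is
a completion, so is \(2y-c\). Set
\[
 \Psi=\max_{y\in\cY}\langle J,y\rangle\le F_L .
\]

\begin{lemma}\label{lem:gap}
For large \(L\) the set \(\cY\) is nonempty, and \(\E[F_L-\Psi]=o(n)\).
\end{lemma}

\begin{proof}
The restriction of \((b+b')/2\) satisfies (a) and (c) by
Lemma~\ref{lem:paths}. By \eqref{eq:h} and the ergodic theorem, it satisfies
(b) with probability tending to one. On this event,
Lemma~\ref{lem:comparison}(i) gives \(F_L-\Psi\le B_L\). On the complement, use
\(F_L-\Psi\le2\sum_{\cE_L}|J_e|\) and the Cauchy--Schwarz inequality.
\end{proof}

Let \(Y\) be the maximizer, which is unique by \eqref{eq:generic}, and let
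\(U\) be an independent uniform vertex of \(\Lambda_L\). If \(U\in V(Y)\),
choose a uniform completion \(c\) and a uniform orientation of the path through
\(U\). Label its vertices \(U_k\), with \(U_0=U\), and set
\[
 e_k=\{U_{k-1},U_k\},\qquad X_k=J_{e_k}c_{e_k}.
\]
Put \(X_k=0\) beyond the ends of the path, and define
\(Q_L=\PP(U\in V(Y),\ X\in\cdot\,)\).

\begin{proposition}\label{prop:limit}
Along a subsequence, \(Q_L\) converges weakly to a shift-invariant measure
\(Q\) of mass \(q>0\). Moreover,
\begin{equation}\label{eq:upper}
 \frac1\ell\sum_{k=1}^\ell Q[|S_k|]\le C\ell^{1/d},\qquad \ell\ge2 .
\end{equation}
\end{proposition}

\begin{proof}
Each \(|X_k|\) is bounded by the largest \(|J_e|\) within distance \(|k|+1\) of
\(U\), which gives tightness. Moving one step forward is an injective map on
oriented wall vertices, and it leaves \(\Lambda_L\) for only \(O(L^{d-1})\) of
them. Hence every limit is shift invariant. Fix \(r_*\) with \(h(r_*)\ge2\). By
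(b), at least \(n/2\) vertices satisfy \(\rho_Y<r_*\). Thus \(|V(Y)|\ge cn\)
for large \(L\), and \(q>0\).

To prove \eqref{eq:upper}, mark each vertex of \(\Lambda_L\) with probability
\(1/\ell\), independently of everything else, and set
\(s=\lceil\ell^{1/d}\rceil\). Let \(\Gamma\subset\cE_L\) consist of the lines
parallel to the first axis through the points of \(s\Z^d\cap\Lambda_L\),
together with a path of length at most \(ds\) from each mark to one of these
lines. We choose \(\Gamma\) as a function of the marks. For \(L\ge s\),
\[
 \E\sum_{e\in\Gamma}|J_e|\le Cn\big(s^{1-d}+s/\ell\big)\le Cn\,\ell^{1/d-1}.
\]
Each mark is joined to \(\Lambda_L^c\) in \(\Gamma\). Parity violations at any
set of marks can therefore be repaired by reversing a subset of \(\Gamma\).

Let \(I\) range over the wall segments between consecutive marks, and set
\(S_I=\sum_{e\in I}J_ec_e\) for a completion \(c\). Reverse \(c\) on the
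segments with \(S_I<0\), reverse \(2Y-c\) on those with \(S_I>0\), and repair
both configurations. Averaging their values gives
\[
 F_L\ge\Psi+\sum_I|S_I|-2\sum_{e\in\Gamma}|J_e| .
\]
A given wall segment in \(\Lambda_L\) with \(k\le\ell\) edges is one of the
\(I\) with probability \(\ell^{-2}(1-1/\ell)^{k-1}\ge e^{-1}\ell^{-2}\). By
Lemma~\ref{lem:gap},
\[
 \ell^{-2}\sum_{k=1}^\ell\E\big[|S_k|;\ U\in V(Y),\ U_k\in\Lambda_L\big]
 \le C\ell^{1/d-1}+o(1).
\]
Lower semicontinuity under weak convergence yields \eqref{eq:upper}.
\end{proof}

We work along this subsequence from now on. The next lemma shows that the sums
do not stay in a bounded set.

\begin{lemma}\label{lem:dispersion}
For every \(K<\infty\),
\begin{equation}\label{eq:dispersion}
 \frac1\ell\sum_{k=1}^\ell Q(|S_k|\le K)\longrightarrow0 .
\end{equation}
\end{lemma}

\begin{proof}
We first show that, under \(Q\), the conditional law of \(X_1\) given
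\(\widehat X=(X_k)_{k\ne1}\) has no atoms. For an edge \(e\), let \(Y^e\)
maximize \(\langle J,y\rangle\) over \(\{y\in\cY:y_e=0\}\); edges for which
this set is empty are omitted. Then \(Y^e\) does not depend on \(J_e\), and
\(Y=Y^e\) on \(\{Y_e=0\}\). For \(u\in\Lambda_L\) and \(e\ni u\), read
\(\widehat X\) along the wall of \(Y^e\), with \(U_0=u\), \(e_1=e\), and a
uniform completion. Let \(\widehat Q_L\) be \((2n)^{-1}\) times the sum of the
laws so obtained. These measures have mass at most \(d\) and are tight.
Dropping the indicator of \(\{Y_e=0\}\) shows that the image of \(Q_L\) under
\(X\mapsto(\widehat X,|X_1|)\) is dominated by
\(\widehat Q_L\otimes\operatorname{Law}(|J_e|)\). Domination passes to
subsequential weak limits, which proves the assertion.

The invertible map \((X,t)\mapsto(\sT X,t+X_1)\) preserves \(Q\otimes\dd t\).
Let \(f=\one_{[-K-1,K+1]}\). By the mean ergodic theorem, the averages
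\[
 \frac1\ell\sum_{k=1}^\ell f(t+S_{-k})
 \qquad\text{and}\qquad
 \frac1\ell\sum_{k=1}^\ell f(t+S_k)
\]
have the same limit \(\psi\) in \(L^2(Q\otimes\dd t)\). The first is a function
of \(((X_k)_{k\le0},t)\), and the second is a function of
\(((X_k)_{k\ge2},t+X_1)\). Thus, \(Q\)-almost everywhere,
\[
 \psi(X,\cdot)=\psi_-\big((X_k)_{k\le0},\cdot\big)
 =\psi_+\big((X_k)_{k\ge2},\cdot+X_1\big)\quad\text{in }L^2(\R).
\]
A nonzero element of \(L^2(\R)\) has no period. On the event
\(\{\psi_-\ne0\}\), the last identity therefore determines \(X_1\) from
\(\widehat X\). It follows that \(\psi=0\). Integrating the second average over
\(|t|\le1\) gives \eqref{eq:dispersion}.
\end{proof}

\section{Defect energies and reflection symmetry}\label{sec:defect}

In this section, we show that \(Q\) dominates a nonzero \(\sR\)-invariant
measure. We first bound the effect of one parity defect on the optimal value.
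We then find vertices at which a defect has no effect on the optimizer.

\subsection{Tightness of the defect energy}

For \(u\in\Lambda_L\), define \(\cY^u\) in the same way as \(\cY\), except that
the product in (c) must equal \(-1\) at \(v=u\) if \(u\notin V(y)\). Since (c)
imposes nothing at wall vertices,
\begin{equation}\label{eq:both}
 u\in V(y)\quad\Longrightarrow\quad
 \big(y\in\cY\iff y\in\cY^u\big).
\end{equation}
Set
\[
 g(u)=\max_{y\in\cY^u}\langle J,y\rangle-\Psi .
\]
In the variables \(\eta_e=y_e\sgn J_e\), the objective is
\(\langle w,\eta\rangle\), conditions (a) and (b) are unchanged, and (c)
becomes \(\prod_{e\ni v}\eta_e=\phi_v\). The problem on \(\cY\) thus depends
only on \(\omega\), and the problem on \(\cY^u\) is the same problem for
\(\theta_u\omega\). In particular,
\begin{equation}\label{eq:antisymmetry}
 g(u)(\theta_u\omega)=-g(u)(\omega).
\end{equation}

\begin{lemma}\label{lem:tight}
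\(\lim_{K\to\infty}\sup_L\PP(|g(U)|>K)=0\).
\end{lemma}

\begin{proof}
Reversing \(Y\) along a shortest path from \(u\) to \(V(Y)\cup\Lambda_L^c\)
gives an element of \(\cY^u\). If \(\rho_Y(u)\le r\), then \(-g(u)\) is at most
twice the sum of the \(|J_e|\) in the ball of radius \(r\) about \(u\). By (b),
\(\PP(\rho_Y(U)>r)\le1/h(r)\). This controls the lower tail uniformly in \(L\).
For the upper tail, use \eqref{eq:antisymmetry} and \eqref{eq:modulus} with
\(A=\{g(u)<-K\}\), and average over \(u\).
\end{proof}

\subsection{Neutral vertices and the reflection}

Call \(u\) \emph{neutral} if \(\langle J,\cdot\rangle\) has the same unique
maximizer on \(\cY\) and on \(\cY^u\). A neutral vertex belongs to \(V(Y)\).
Neutrality depends only on \(\omega\) and is invariant under \(\theta_u\).

\begin{proposition}\label{prop:neutral}
\(\liminf_L\PP(U\text{ is neutral})>0\).
\end{proposition}

\begin{proof}
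\emph{Choice of three vertices.}
By Lemma~\ref{lem:tight}, fix \(K>0\) such that \(\PP(g(U)>K)\le q/100\) for
all \(L\). Let \(a_0,a_1,a_2\) be independent and uniform on
\(\{1,\ldots,\ell\}\). By \eqref{eq:dispersion}, for large \(\ell\) the three
values \(S_{a_i}\) are pairwise more than \(K\) apart on a set of measure at
least \(q/2\). Their six orderings have equal measure. By shift invariance,
there are integers \(j,k\) with
\[
 Q(S_j>K,\ S_k<-K)\ge q/12 .
\]
Let \(m=\max\{|j|,|k|\}\). Let \(G_u\) be the event that \(u\in V(Y)\), that
\(|J_e|\le M\) for all edges with an endpoint within distance \(m\) of \(u\),
and that, for some orientation and completion with \(U_0=u\),
\begin{equation}\label{eq:good}
 U_{-m},\ldots,U_m\in\Lambda_L,\qquad S_j>K,\quad S_k<-K,\qquad
 g(u),\,g(U_j),\,g(U_k)\le K .
\end{equation}
Moving a fixed number of steps along the wall is injective, so each of the last
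three conditions removes probability at most \(q/100\). The conditions on \(S\)
define an open set. Hence we can fix \(M\) such that \(\PP(G_U)\ge q/25\) for
all large \(L\) in the subsequence.

\smallskip
\noindent\emph{Freezing the adjacent edges.}
Fix \(J\in G_u\). Let \(A\) be the set of non-wall edges incident to
\(U_{-m},\ldots,U_m\), and suppose that
\begin{equation}\label{eq:push}
 \widetilde J_e=J_e\quad(e\notin A),\qquad
 (\widetilde J_e-J_e)Y_e>K\quad(e\in A).
\end{equation}
We claim that \(u\) is neutral for \(\widetilde J\). In what follows, \(Y\),
\(g\), \(c\) and \(S\) refer to \(J\). For any \(z\in\{-1,0,1\}^{\cE_L}\),
\begin{equation}\label{eq:split}
 \langle\widetilde J,z-Y\rangle=\langle J,z-Y\rangle
 +\sum_{e\in A}(\widetilde J_e-J_e)(z_e-Y_e).
\end{equation}
Each term of the last sum is zero if \(z_e=Y_e\), and is less than \(-K\)
otherwise. In particular, \(Y\) is still the unique maximizer on \(\cY\).

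Let \(z\) be any maximizer for \(\widetilde J\) on \(\cY^u\). By
\eqref{eq:both}, \(Y\in\cY^u\), so the left side of \eqref{eq:split} is
nonnegative. Also, \(\langle J,z-Y\rangle\le g(u)\le K\). Therefore
\begin{equation}\label{eq:frozen}
 z=Y\ \text{ on }A,\qquad \langle J,z\rangle\ge\Psi .
\end{equation}
At each \(U_i\), \(|i|\le m\), only the edges \(e_i\) and \(e_{i+1}\) can then
belong to \(W(z)\). By (a), either all of \(e_{-m},\ldots,e_{m+1}\) belong to
\(W(z)\), or none does.

Suppose that none does. The parity conditions on \(z\) then apply at each
\(U_i\). Comparing them with those on \(c\), we find a sign \(\epsilon\) such
that
\[
 z_{e_i}=\epsilon c_{e_i}\quad(-m\le i\le0),\qquad
 z_{e_i}=-\epsilon c_{e_i}\quad(1\le i\le m+1).
\]
For \(i\in\{j,k\}\), reverse \(z\) on the segment from \(u\) to \(U_i\). This
moves the defect to \(U_i\), gives an element of \(\cY^{U_i}\), and changes
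\(\langle J,z\rangle\) by \(2\epsilon S_i\). By \eqref{eq:frozen},
\[
 g(U_j)\ge2\epsilon S_j,\qquad g(U_k)\ge2\epsilon S_k .
\]
For either value of \(\epsilon\), this contradicts \eqref{eq:good}. Hence
\(u\in V(z)\). Then \(z\in\cY\) by \eqref{eq:both}, and so \(z=Y\). This proves
the claim.

\smallskip
\noindent\emph{Conclusion.}
Given \(u\), the pair \((A,Y|_A)\) has at most \(C_m\) possible values. Fix one
that occurs together with \(G_u\) with probability at least
\(\PP(G_u)/C_m\). Obtain \(\widetilde J\) by resampling the couplings
independently on this deterministic set \(A\); it has the law of \(J\). Since
\(\varphi>0\), the event that \(\widetilde J_eY_e>M+K\) for all \(e\in A\) has
probability bounded below independently of \(u\) and \(L\). It implies
\eqref{eq:push}. Thus \(\PP(u\text{ is neutral})\ge c\,\PP(G_u)\), and
averaging over \(u\) finishes the proof.
\end{proof}

\begin{proposition}\label{prop:reflection}
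There is a nonzero \(\sR\)-invariant measure \(Q'\le Q\).
\end{proposition}

\begin{proof}
Define
\[
 Q'_L[\Phi]=\E\big[\min\{1,r_U\}\,\one_{\{U\text{ neutral}\}}\,\Phi(X)\big].
\]
Then \(Q'_L\le Q_L\). Its mass is bounded below by
Proposition~\ref{prop:neutral}, because \(r_U\) is positive and has a fixed
distribution.

If \(u\) is neutral, replacing \(\omega\) by \(\theta_u\omega\) changes neither
\(w\) nor the optimizer \(\eta\). Along the wall,
\(X_k=w_{e_k}\bar\eta_{e_k}\), where \(\bar\eta\) extends \(\eta\) subject to
\(\prod_{e\ni v}\bar\eta_e=\phi_v\) at all vertices of \(\Lambda_L\). Only the
equation at \(u\) has changed. So the two possible sequences \(\pm X\) are
replaced by \(\pm\sR X\). Neutrality and the measure with density
\(\min\{1,r_u\}\) are both \(\theta_u\)-invariant. Hence \(Q'_L\) is
\(\sR\)-invariant. Since \(\sR\) is continuous, any subsequential limit has the
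required properties.
\end{proof}

\section{Growth of stationary sums with a reflection}\label{sec:growth}

In this section, we prove that the properties obtained so far are
incompatible. The argument uses no feature of the lattice model.

\begin{theorem}\label{thm:growth}
Let \(Q\) be a finite shift-invariant measure on \(\R^\Z\) that satisfies
\eqref{eq:dispersion} for every \(K\) and dominates a nonzero \(\sR\)-invariant
measure \(Q'\). Then there is no \(\gamma\in[0,1/2)\) for which
\begin{equation}\label{eq:slow}
 \frac1\ell\sum_{k=1}^\ell Q[|S_k|]=O(\ell^\gamma).
\end{equation}
\end{theorem}

\subsection{Approximate independence of signs}

We begin with a normalization. Let \(\xi=\mathrm dQ'/\mathrm dQ\), and let
\(\bar\xi\) be the limit of its ergodic averages. Like every shift-invariant
function, \(\bar\xi\) has a version depending only on \((X_k)_{k\le0}\), and
this version is \(\sR\)-invariant. Replace \(Q\) by
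\(Q(\,\cdot\mid\bar\xi>0)\) and \(\xi\) by \(\xi/\bar\xi\). This preserves
\eqref{eq:dispersion} and \eqref{eq:slow}. We may therefore assume that \(Q\)
is a probability measure, that \(\xi Q\) is \(\sR\)-invariant, and that
\[
 \varepsilon_k:=Q\Big[\Big|\frac1k\sum_{t=1}^k\xi\circ\sT^t-1\Big|\Big]
 \longrightarrow0 .
\]

\begin{lemma}\label{lem:window}
If \(|\Phi|\le1\) and \(\Phi\) does not depend on \(X_{s+1},\ldots,X_{s+k}\),
then \(|Q[\Phi\circ\sR_s]-Q[\Phi]|\le2\varepsilon_k\).
\end{lemma}

\begin{proof}
The measure \((\xi\circ\sT^t)Q\) is \(\sR_t\)-invariant, and
\(\Phi\circ\sR_t=\Phi\circ\sR_s\) for \(s<t\le s+k\). For these \(t\),
\(Q[(\xi\circ\sT^t)(\Phi\circ\sR_s-\Phi)]=0\). Now average over \(t\).
\end{proof}

We shall use Erd\H{o}s's Littlewood--Offord inequality \cite{Erdos}: if at
least \(N\) of the real numbers \(z_i\) have modulus at least \(\tau>0\), and
the \(\epsilon_i\) are independent fair signs, then \(\sum_i\epsilon_iz_i\)
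lies in a given half-open interval of length \(2\tau\) with probability at most
\(N^{-1/2}\).

\subsection{A monotone logarithmic spread}

Lemma~\ref{lem:window} has no rate, so it cannot be iterated directly at the
level of moments. We instead use a quantity that cannot decrease when blocks
are merged. For \(t\ge1\) and a finite set \(I\subset\Z\), put
\[
 \kappa_t(x)=\min\{1,|x|/t\},\qquad
 D_I(t)=\frac1{|I|^2}\sum_{x,x'\in I}\kappa_t(S_x-S_{x'}).
\]
A direct computation gives
\begin{equation}\label{eq:square}
 1-D_I(t)=\frac1t\Big\|\frac1{|I|}\sum_{x\in I}\one_{[S_x,S_x+t]}
 \Big\|_{L^2(\R)}^2 .
\end{equation}
Split \(\{1,\ldots,m\ell\}\) into consecutive blocks \(I_1,\ldots,I_m\) of
length \(\ell\), and set
\[
 \pi(t)=\frac1m\sum_{i=1}^mD_{I_i}(t),\qquad
 \Pi(t)=D_{\{1,\ldots,m\ell\}}(t).
\]
These functions are continuous and decrease to zero. By \eqref{eq:square} and
convexity, \(\Pi\ge\pi\) for every \(X\). For \(p\in(0,1)\), define
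\[
 t_p=\inf\{t\ge1:\pi(t)\le p\},\qquad T_p=\inf\{t\ge1:\Pi(t)\le p\}.
\]
Then \(T_p\ge t_p\) for every \(X\).

\begin{lemma}\label{lem:quantile}
For every \(p\in(0,1)\) and \(a\in(0,1/2)\),
\[
 \lim_{m\to\infty}\liminf_{\ell\to\infty}Q(T_p\ge m^at_p)=1 .
\]
\end{lemma}

\begin{proof}
In this proof, \(o(1)\) denotes a quantity that tends to zero in probability
when first \(\ell\to\infty\) and then \(m\to\infty\). By
\eqref{eq:dispersion}, \(Q[1-\pi(t)]\to0\) as \(\ell\to\infty\) for each fixed
\(t\). Hence \(t_p\to\infty\) in probability, and \(\pi(t_p)=p\) with
probability tending to one.

\smallskip
\noindent\emph{Sampling the blocks.}
Choose \(k=k(m)\) with \(m\varepsilon_k\to0\). Sample two uniform points
\(s_i,s'_i\) in each \(I_i\), independently of one another and of \(X\). Obtain
\(\widetilde X\) from \(X\) by setting to zero the \(k\) coordinates that
follow each of these \(2m\) points, and let \(\widetilde S\) be its partial
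sums. Increments of \(S\) and \(\widetilde S\) differ by at most \(\Delta\),
the sum of the moduli of the removed coordinates. For fixed \(m\), \(\Delta\)
is tight as \(\ell\to\infty\). Thus \(\Delta/t_p=o(1)\). Set
\[
 Z_i=|\widetilde S_{s_i}-\widetilde S_{s'_i}|,\qquad
 \mathcal I=\{i:Z_i\ge t_p/\log m\}.
\]
Given \(X\), the variables \(\kappa_{t_p}(S_{s_i}-S_{s'_i})\) are independent,
take values in \([0,1]\), and have average mean \(\pi(t_p)\). The \(i\)-th one
is at most \(\one_{\{i\in\mathcal I\}}+1/\log m+\Delta/t_p\). Chebyshev's
inequality gives
\begin{equation}\label{eq:manyblocks}
 |\mathcal I|/m\ge p-o(1).
\end{equation}

\smallskip
\noindent\emph{Counting separated pairs.}
Let \(N=\lceil m/\log m\rceil\). For \(x\in I_i\) and \(x'\in I_j\), let
\(\tau(x,x')\) be the \(N\)-th largest of the \(Z_r\) with \(r\) strictly
between \(i\) and \(j\). Set \(\tau=0\) if there are fewer than \(N\) such
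indices.

For a given \(j\), at most \(2N\) indices \(i\in\mathcal I\setminus\{j\}\) have
fewer than \(N\) elements of \(\mathcal I\) strictly between \(i\) and \(j\).
Consider the ordered pairs \((i,j)\) with at least one entry in \(\mathcal I\).
After at most \(4Nm+m\) of them are discarded, all the others satisfy
\(\tau\ge t_p/\log m\). By \eqref{eq:manyblocks},
\begin{equation}\label{eq:manypairs}
 \frac{\#\{(x,x'):\tau(x,x')\ge t_p/\log m\}}{(m\ell)^2}
 \ge1-(1-p)^2-o(1).
\end{equation}

\smallskip
\noindent\emph{Randomizing the signs.}
Let \(\lambda=2m^a\log m\). Fix \(x,x'\) and the sampled points, and consider
the event
\begin{equation}\label{eq:small}
 |\widetilde S_x-\widetilde S_{x'}|<\lambda\,\tau(x,x').
\end{equation}
It does not depend on the removed coordinates. For \(r\) strictly between the
blocks of \(x\) and \(x'\), the map \(\sR_{s_r}\sR_{s'_r}\) reverses one
summand of modulus \(Z_r\) in \(\widetilde S_x-\widetilde S_{x'}\). It changes
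neither the other summands nor any \(Z_i\), so it preserves \(\tau\). By
repeated use of Lemma~\ref{lem:window}, applying any collection of these maps
changes the probability of \eqref{eq:small} by at most \(4m\varepsilon_k\).
Average over all collections and apply the Littlewood--Offord inequality. The
probability of \eqref{eq:small} is at most
\[
 \frac{\lceil\lambda\rceil}{\sqrt N}+4m\varepsilon_k ,
\]
which tends to zero since \(a<1/2\). By Markov's inequality, the fraction of
pairs \((x,x')\) satisfying \eqref{eq:small} is \(o(1)\).

\smallskip
\noindent\emph{Conclusion.}
If a pair is counted in \eqref{eq:manypairs} and violates \eqref{eq:small},
then \(|S_x-S_{x'}|\ge2m^at_p-\Delta\). This is at least \(m^at_p\) when
\(\Delta\le t_p\). Hence
\[
 \Pi(m^at_p)\ge p+p(1-p)-o(1).
\]
Since \(\Pi(m^at_p)>p\) implies \(T_p\ge m^at_p\), the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
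Assume \eqref{eq:slow}, and set
\[
 G(\ell)=Q\Big[\int_1^\infty D_{\{1,\ldots,\ell\}}(t)\,\frac{\mathrm dt}t\Big].
\]
We have \(\int_1^\infty\kappa_t(x)\,\mathrm dt/t\le1+\log(1+|x|)\). Jensen's
inequality and shift invariance therefore give
\begin{equation}\label{eq:Gupper}
 G(\ell)\le\gamma\log\ell+C .
\end{equation}
Choose \(\gamma<a'<a<1/2\). By shift invariance, the layer-cake formula, and
the inequality \(T_p\ge t_p\),
\[
 G(m\ell)-G(\ell)=\int_0^1Q\big[\log(T_p/t_p)\big]\dd p
 \ge a\log m\int_0^1Q(T_p\ge m^at_p)\dd p .
\]
By Lemma~\ref{lem:quantile} and Fatou's lemma, there are \(m\ge2\) and
\(\ell_0\) such that the right side is at least \(a'\log m\) for all
\(\ell\ge\ell_0\). Then \(G(m^j\ell_0)\ge ja'\log m\) for every \(j\), which
contradicts \eqref{eq:Gupper}.
\end{proof}

\section{Uniqueness and proof of the main result}\label{sec:uniqueness}

In this section, we exclude invariant walls and deduce the four assertions of
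the main theorem.

\begin{proposition}\label{prop:unique}
Under Assumption~A, every triple as in Lemma~\ref{lem:paths} satisfies
\(b=b'\) almost surely.
\end{proposition}

\begin{proof}
Otherwise, Proposition~\ref{prop:limit}, Lemma~\ref{lem:dispersion} and
Proposition~\ref{prop:reflection} provide a measure \(Q\) that satisfies the
hypotheses of Theorem~\ref{thm:growth}. By \eqref{eq:upper}, it also satisfies
\eqref{eq:slow} with \(\gamma=1/d<1/2\). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Part \textup{(i)}.}
An invariant ground state exists by Lemma~\ref{lem:comparison}(ii), applied to
the finite-volume maximizers. Given two invariant ground states, sample them
conditionally independently given \(J\). The resulting triple is translation
invariant, so the two samples agree by Proposition~\ref{prop:unique}. Both
conditional laws are therefore the same point mass, at a configuration
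\(b^*(J)\). Invariance of the law implies that \(b^*\) is almost surely
covariant.

\smallskip
\noindent\emph{Part \textup{(ii)}.}
If the assertion fails, there are \(\delta>0\) and, along a sequence
\(L\to\infty\), random \(b^L\in\Omega_L\) such that
\[
 \E[F_L-\langle J,b^L\rangle]=o(n),\qquad \E\,d_L(b^L,b^*)\ge\delta n .
\]
By Lemma~\ref{lem:comparison}(ii) and part (i), the pair \((J,b^L)\), viewed
from a uniform vertex, converges in law to \((J,b^*)\). For each edge \(e\) at
the origin, approximate \(b^*_e\) within \(\varepsilon\) in \(L^1\) by a
bounded continuous function of finitely many couplings. The translated
couplings always have the original law, so
\[
 \limsup_L\frac1n\sum_{v\in\Lambda_L}\E|b^L_{e+v}-b^*_{e+v}|\le2\varepsilon .
\]
As \(\varepsilon\) is arbitrary, \(\E\,d_L(b^L,b^*)=o(n)\), a contradiction.

\smallskip
\noindent\emph{Part \textup{(iii)}.}
Let \(\mathcal D_L\) be the maximum of \(d_L(b,b^*)\) over all
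\(b\in\Omega_L\) with \(\langle J,b\rangle\ge F_L-B_L\). Since \(B_L/n\to0\) in
probability, part (ii) gives \(\E\mathcal D_L=o(n)\). Cover a larger box
\(\Lambda_{L'}\) by the translates of \(\Lambda_L\) under \((2L+1)\Z^d\).
Lemma~\ref{lem:comparison}(i) applies to every ground state in each of them.
The ergodic theorem for this sublattice yields, almost surely,
\[
 \limsup_{L'\to\infty}\frac1{|\Lambda_{L'}|}
 \sup_{b\in\mathcal G(J)}d_{L'}(b,b^*)\le\frac{\E\mathcal D_L}{|\Lambda_L|}.
\]
Now let \(L\to\infty\).

\smallskip
\noindent\emph{Part \textup{(iv)}.}
Order the edges lexicographically by their lower endpoint and then by
direction. Let \(\mathcal F_e\) be generated by the couplings up to and
including \(e\). Write \(J^{e,t}\) for \(J\) with \(J_e\) replaced by \(t\),
let \(J'_e\) be an independent copy of \(J_e\), and let \(b^L(J)\) attain
\(F_L\). The function \(t\mapsto F_L(J^{e,t})\) is Lipschitz, with derivative
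\(b^L_e(J^{e,t})\) almost everywhere. Hence
\[
 F_L-\E F_L=\sum_{e\in\cE_L}\Delta^L_e,\qquad
 \Delta^L_e=\E\Big[\int_{J'_e}^{J_e}b^L_e(J^{e,t})\dd t\,\Big|\,
 \mathcal F_e\Big].
\]
Define \(\Delta_e\) by the same formula with \(b^*\) in place of \(b^L\). This
is well defined because \(\varphi>0\). Both families are martingale
differences, since the integrals are antisymmetric in \((J_e,J'_e)\).

By part (ii),
\[
 \frac1n\sum_{e\in\cE_L}\int_\R
 \PP\big(b^L_e(J^{e,t})\ne b^*_e(J^{e,t})\big)\varphi(t)\dd t\longrightarrow0 .
\]
As \(\varphi>0\), the same holds for Lebesgue measure on each bounded interval.
The two integrals defining \(\Delta^L_e\) and \(\Delta_e\) differ by at most
\(2|J_e-J'_e|\), which is square integrable. Truncating \(J_e\) and \(J'_e\)
and using orthogonality, we obtain
\[
 \frac1n\E\Big(F_L-\E F_L-\sum_{e\in\cE_L}\Delta_e\Big)^2
 =\frac1n\sum_{e\in\cE_L}\E(\Delta^L_e-\Delta_e)^2\longrightarrow0 .
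\]
The field \((\Delta_e)\) is a square-integrable, translation-covariant function
of \(J\). Therefore \(n^{-1}\E\max_{e\in\cE_L}\Delta_e^2\to0\), and
\(n^{-1}\sum_{e\in\cE_L}\Delta_e^2\to\sigma^2\) in \(L^1\), where \(\sigma^2\)
is the sum of \(\E\Delta_e^2\) over the \(d\) edge directions. The martingale
central limit theorem \cite{McLeish} gives the convergence in law, and the
\(L^2\) approximation gives the convergence of the variance.

It remains to check that \(\sigma^2>0\). The function
\(t\mapsto\E[\Delta_e\mid J_e=t]\) has derivative \(\E\,b^*_e(J^{e,t})\) almost
everywhere. The ground state inequality forces \(b^*_e=1\) when \(J_e\) exceeds
the sum of the moduli of the other three couplings on a unit square containing
\(e\). The derivative thus tends to \(1\) as \(t\to\infty\), so \(\Delta_e\) is
not almost surely zero.
\end{proof}

\end{document}
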